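# Asymptotic Normality of Quantile, Rank and Robust Regression Estimators with $p=o(n)$ Dependent Covariates

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper determines how many covariates the classical normal approximation in robust regression can tolerate under a broad class of random designs. For non-smooth losses, the standard theory requires the dimension $p$ to be of smaller order than $n^{1/3}$. We prove that $p=o(n)$ suffices for regression quantiles, Jaeckel's rank estimators with bounded scores, and M-estimators with convex Lipschitz losses. Every contrast of the slopes is asymptotically linear and normal, is centered at the true value, and has the same variance as in fixed dimension. The covariates may be dependent and skewed, provided that they are sub-Gaussian, have a smooth density and satisfy a Poincaré inequality. The errors need neither moments nor symmetry. The condition $p=o(n)$ cannot be relaxed. The proof uses an exact formula for the law of the design given the fit, in which the curvature of the loss is carried by only $p$ pairs of observations.

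## 1 Introduction

Quantile regression, rank regression and Huber's estimator are standard tools for data with outliers, and they are often fitted with many control variables. The reported standard errors, however, come from a theory in which the number of covariates $p$ is fixed. Huber (1973) asked how fast $p$ may grow with the sample size $n$ before this theory breaks down. The question is hardest for the check loss and for rank-based losses, which are piecewise linear.

In this paper, we answer the question for the slopes under smooth, concentrated random designs: the classical theory holds when $p/n\to0$, and in general no further. The result has three features. First, it covers non-smooth and non-separable losses, with no smoothing or bias correction. Second, it allows dependent, non-Gaussian covariates and holds for every contrast. Third, it allows asymmetric errors and errors without moments.

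For smooth losses, Huber's condition $p^3/n\to0$ was weakened by Yohai and Maronna (1979), and then to $(p\log n)^{3/2}/n\to0$ by Portnoy (1985); see also Mammen (1989). For regression quantiles, Welsh (1989) and He and Shao (2000) need $p^3/n\to0$ up to logarithms, and cubic conditions remain in use (Jacobson, Ham and Sherwood, 2026). He, Pan, Tan and Zhou (2023) reach $p^{8/3}/n\to0$ by smoothing the loss, and they describe the gap between smooth and non-smooth losses as a price that may have to be paid. For rank estimators, Jaeckel (1972) treats fixed $p$, and Tu, Wu, Zhang and Zhou (2026) give a Bahadur representation with an explicit remainder. Results for $p$ proportional to $n$, reviewed in Section 4, use a Gaussian design or a smooth loss.

We study the linear model
$$Y_i=x_i^\top\beta^*+\varepsilon_i,\qquad i=1,\dots,n,\tag{1}$$
where the pairs $(x_i,\varepsilon_i)$ are i.i.d., $x_i\in\mathbb R^p$ is independent of $\varepsilon_i$, and the intercept is part of $\varepsilon_i$. The target is a contrast $a^\top\beta^*$, where the deterministic vector $a\ne0$ may depend on $n$.

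Our approach does not expand the estimating equation. We condition on the estimator and its residuals, and study the remaining randomness of the design. One row of the design can then be moved freely if the other rows are shifted slightly to preserve the estimating equation. The residuals stay fixed, so the discontinuities of the score play no role. The cost is a Jacobian determinant, which we control by writing the curvature of the loss as a double sum over pairs of observations.

Our conditions exclude fixed designs, discrete covariates and heteroskedastic errors, which several of the earlier results allow. We make no claim about the intercept, which can have a bias of order $p/n$ (Bai, Mei, Wang and Xiong, 2021).

Section 2 defines the estimators and derives the conditional law of the design. Section 3 states the main theorem and the resulting tests. Section 4 compares it with existing results and shows that the growth condition is sharp. All proofs are in the Supplementary Material.

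## 2 A Pair Representation of Robust Regression

### 2.1 Dispersion Functions and Their Scores

Let $X$ be the matrix with rows $x_i^\top$, let $y=(Y_1,\dots,Y_n)^\top$, and write $\|\cdot\|$ for Euclidean and operator norms. Let $\hat\beta$ be any measurable minimizer of $L(y-X\beta)$, where $L$ has one of two forms.

**(M)** $L(r)=\min_\alpha\sum_i\rho(r_i-\alpha)$, where $\rho$ is convex and Lipschitz and $\rho(u)\to\infty$ as $|u|\to\infty$. This includes regression quantiles (Koenker and Bassett, 1978) and Huber's estimator with a fixed threshold.

**(R)** $L(r)=\sum_k[J\{k/(n+1)\}-\bar J_n]\,r_{(k)}$, where $r_{(1)}\le\dots\le r_{(n)}$, the function $J$ is bounded, nondecreasing and nonconstant on $(0,1)$, and $\bar J_n$ is the mean of the $n$ scores. The Wilcoxon choice $J(u)=u$ gives a multiple of $\sum_{i<j}|r_i-r_j|$.

Let $F$ and $f$ be the distribution function and density of the errors. In case (M), put $\psi_0(u)=\rho'(u-\alpha_0)$, where $E\rho'(\varepsilon_1-\alpha_0)=0$. In case (R), put $\psi_0=J\circ F-\int_0^1J$. Define
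$$A=E\psi_0^2(\varepsilon_1),\qquad \Gamma=\int f\,d\psi_0,\qquad \sigma^2=A/\Gamma^2 .$$
Thus $\sigma^2=\tau(1-\tau)/f^2\{F^{-1}(\tau)\}$ for the $\tau$th regression quantile, and $\sigma^2=\{12(\int f^2)^2\}^{-1}$ for the Wilcoxon estimator.

We call an event *negligible* if its probability is $O(n^{-k})$ for every $k$. Functions of a real variable act on vectors coordinatewise. The next lemma collects the properties of $L$ that we use.

**Lemma 1.** *Suppose Condition (C2) in Section 3.1 holds.*

*(i) $L$ is convex, is invariant under permutations and under adding a constant to all coordinates, and is submodular: $L(r\vee r')+L(r\wedge r')\le L(r)+L(r')$. The coordinates of its subgradients are bounded by a constant.*

*(ii) For each $\eta>0$ there is $t>0$ such that, outside a negligible event, $\|\psi-\psi_0(\varepsilon)\|\le\eta\sqrt n$ whenever $\psi\in\partial L(r)$ and $\|r-\varepsilon\|\le t\sqrt n$.*

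### 2.2 The Law of the Design Given the Fit

The next construction is used only in the proofs. Let $\xi$ have a smooth density supported in the unit ball of $\mathbb R^n$. For $\varsigma>0$, put
$$L_\varsigma(r)=EL(r+\varsigma\xi)+\frac\varsigma2\sum_i(r_i-\bar r)^2 .$$
By Lemma 1(i), the Hessian of $L_\varsigma$ has negative off-diagonal entries and zero row sums. Hence
$$\nabla^2L_\varsigma(r)=\sum_{i<j}d_{ij}(r)(e_i-e_j)(e_i-e_j)^\top,\qquad d_{ij}(r)\ge\varsigma/n .$$
For a set $Q$ of $p$ pairs $(i,j)$, let $X_Q$ be the square matrix with rows $(x_i-x_j)^\top$. The Cauchy–Binet formula gives
$$\det\{X^\top\nabla^2L_\varsigma(r)X\}=\sum_Q\det(X_Q)^2\prod_{(i,j)\in Q}d_{ij}(r).\tag{2}$$

Let $v\in\mathbb R^p$ have a density and be independent of the data. Define
$$b=\arg\min_{b'}\{L_\varsigma(\varepsilon-Xb')+v^\top b'\},\qquad r=\varepsilon-Xb,\qquad\psi=\nabla L_\varsigma(r),\tag{3}$$
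so that $X^\top\psi=v$. Draw $Q$ with probability proportional to its term in (2). Let $B$ be the set of indices occurring in $Q$, so that $|B|\le2p$, and let $\mathcal G=\sigma(r,b,v,Q)$.

**Lemma 2.** *Let $n>p$, and let $x_i$ and $\varepsilon_i$ have densities $e^{-U}$ and $e^{-V}$ as in Section 3.1. Put $W_i(x)=U(x)+V(r_i+x^\top b)$.*

*(i) Given $\mathcal G$, and on $\{\psi\ne0\}$, the matrix $X$ has density proportional to*
$$\det(X_Q)^2\exp\Big\{-\sum_iW_i(x_i)\Big\}\quad\text{on the affine space }\{X:X^\top\psi=v\}.$$

*(ii) If $\mathcal R$ is an event determined by $r$, $G\in C_c^1(\mathbb R^p)$ and $a\in\mathbb R^p$, then*
$$E\{1_{\mathcal R}\,a^\top\nabla G(b)\}=E\Big\{1_{\mathcal R}\,G(b)\sum_iV'(\varepsilon_i)\,a^\top x_i\Big\}.$$

The weights $d_{ij}$, which blow up as $\varsigma\to0$, do not appear in Lemma 2. The loss enters only through $\psi$ and through a determinant involving at most $2p$ rows.

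The lemma is a formula of Kac–Rice type. Maillard, Ben Arous and Biroli (2020) and Asgari, Montanari and Saeed (2025) use such formulas for Gaussian designs on the exponential scale. A sum over bases also appears in the exact density of regression quantiles (Koenker and Bassett, 1978).

## 3 Inference with $p=o(n)$ Covariates

### 3.1 Asymptotic Normality of a Contrast

Let $\mu=Ex_1$ and let $\Sigma=\operatorname{cov}(x_1)$ be nonsingular. We assume the following, with $K$, $f$, $\rho$ and $J$ not depending on $n$.

**(C1)** The law $\nu$ of $\Sigma^{-1/2}(x_1-\mu)$ satisfies:

- (a) $\int e^{u^\top x}d\nu\le e^{K\|u\|^2}$ for all $u$;
- (b) $\operatorname{var}_\nu(G)\le K\int\|\nabla G\|^2d\nu$ for all Lipschitz $G$;
- (c) $\nu$ has density $e^{-U}$ with $U\in C^2(\mathbb R^p)$ and $\|\nabla^2U\|\le K$.

**(C2)** $f=e^{-V}$ with $V\in C^3(\mathbb R)$, $|V''|\le K$ and $|V'''|\le K$.

**(C3)** $p/n\to0$.

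Parts (a) and (b) of (C1) follow from a logarithmic Sobolev inequality. In particular, (C1) holds for every density $e^{-U}$ with $cI\preceq\nabla^2U\preceq CI$, whatever the dependence among its coordinates, and for all its invertible affine images. Condition (C2) covers the normal, logistic, Student and Cauchy laws, as well as skewed and multimodal ones.

**Theorem 1.** *Let $L$ be of the form (M) or (R), and suppose (C1)–(C3) hold. A minimizer exists with probability tending to one. For every choice of minimizer and every deterministic sequence $a\ne0$,*
$$\frac{\sqrt n\,a^\top(\hat\beta-\beta^*)}{(a^\top\Sigma^{-1}a)^{1/2}}=\frac1{\Gamma\sqrt n}\sum_{i=1}^n\frac{a^\top\Sigma^{-1}(x_i-\mu)}{(a^\top\Sigma^{-1}a)^{1/2}}\,\psi_0(\varepsilon_i)+o_P(1)\ \xrightarrow{d}\ N(0,\sigma^2).$$

*Remark.* No logarithm appears in (C3), and no direction is exceptional. The theorem does not bound the Euclidean norm of the Bahadur remainder. Even a bound of order $p/n$ on that norm would give normality only for $p^2=o(n)$.

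### 3.2 Testing a Group of Contrasts

Let $\hat\Sigma$ be the sample covariance matrix and $\hat F$ the empirical distribution function of the residuals. Put $h_n=(p/n)^{1/8}$ and $\hat f(u)=\{\hat F(u+h_n)-\hat F(u-h_n)\}/(2h_n)$. Define
$$\hat\sigma=\frac{\{\tau(1-\tau)\}^{1/2}}{\hat f\{\hat F^{-1}(\tau)\}}\qquad\text{or}\qquad\hat\sigma=\Big(\sqrt{12}\int\hat f\,d\hat F\Big)^{-1}$$
for the regression quantile and the Wilcoxon estimator, respectively.

**Corollary 1.** *Suppose (C1)–(C3) hold. Let $R_n$ be a deterministic $d\times p$ matrix of rank $d$, with $d$ fixed. For either estimator,*
$$n\hat\sigma^{-2}\{R_n(\hat\beta-\beta^*)\}^\top(R_n\hat\Sigma^{-1}R_n^\top)^{-1}R_n(\hat\beta-\beta^*)\xrightarrow{d}\chi^2_d .$$

The usual Wald tests and confidence intervals therefore remain valid throughout the range $p=o(n)$.

## 4 Comparison with Existing Results and Sharpness

### 4.1 Comparison with the Proportional Regime

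For Gaussian designs, normality of contrasts follows from rotation invariance (El Karoui, Bean, Bickel, Lim and Yu, 2013). Bellec, Shen and Zhang (2022) treat penalized robust estimators under such designs. El Karoui (2018) allows non-Gaussian designs built from independent entries, with a smooth loss.

Lei, Bickel and El Karoui (2018) prove coordinatewise normality about the mean for certain fixed designs, with a smooth and strongly convex loss. Louart (2026) allows dependent covariates under a Poincaré inequality, with a smooth, uniformly convex loss and a strongly convex regularizer.

These results reach $p\asymp n$, which ours does not. None of them covers regression quantiles or rank estimators under a dependent non-Gaussian design. Under (C1) and (C2), Theorem 1 raises the admissible dimension for regression quantiles from about $n^{1/3}$ to $o(n)$. It also goes beyond Portnoy's range of about $n^{2/3}$ for smooth losses.

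### 4.2 The Growth Condition Cannot Be Relaxed

Let $I_f=EV'(\varepsilon_1)^2$. The following is a version of the information bound of Donoho and Montanari (2016).

**Proposition 1.** *Let $x_1\sim N(0,I_p)$, let (C2) hold, and let $p/n\to\kappa\in(0,1)$. If $\hat\beta$ is regression equivariant, $\|a\|=1$ and $\sqrt n\,a^\top(\hat\beta-\beta^*)\xrightarrow{d}N(0,\sigma_*^2)$ with $\sigma_*>0$, then $\sigma_*^2\ge\{(1-\kappa)I_f\}^{-1}$.*

For the Wilcoxon estimator with logistic errors, $\sigma^2=1/I_f$. The conclusion of Theorem 1 then fails for every $\kappa\in(0,1)$.

For the $\tau$th regression quantile, take $V(u)=m^{-1}\log\{e^{m\tau u}+e^{m(\tau-1)u}\}$ plus a constant. Then $(\sigma^2I_f)^{-1}=\operatorname{corr}^2\{\psi_0(\varepsilon_1),V'(\varepsilon_1)\}\to1$ as $m\to\infty$. So for every $\kappa\in(0,1)$ the conclusion fails for some error law satisfying (C2).

## Supplementary Material

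### S.1 Preliminaries

By equivariance and Lemma 1(i), we take $\beta^*=0$, $\mu=0$ and $\Sigma=I$. We enlarge $K$ so that it also bounds the coordinates of the subgradients of $L$. Constants $c,C>0$ do not depend on $n$, on $p$, on unit vectors, or on the parameter $\delta$ introduced below. We write $\|\cdot\|_q$ for the norm of $L^q(\nu)$, and use three standard facts.

**(F1)** An $n\times p$ matrix with i.i.d. centered, uniformly sub-Gaussian rows has norm at most $C\sqrt n$ outside a negligible event. Also $\|n^{-1}X^\top X-I\|\to0$ in probability (Vershynin, 2012, Theorem 5.39 and Remark 5.40).

**(F2)** Uniformly over intersections of two open or closed half-spaces in $\mathbb R^{p+1}$, the empirical law of $(x_i,\varepsilon_i)$ differs from the true law by $O_P(\sqrt{p/n})$. This is the Vapnik–Chervonenkis bound (Vershynin, 2018, Section 8.3).

**(F3)** Under (C1)(b), every 1-Lipschitz $G$ satisfies $\int\exp(c|G-\int G\,d\nu|)\,d\nu\le C$ (Ledoux, 2001, Section 3.1). In particular, $\{\|x_i\|>\delta\sqrt n\}$ is negligible for each fixed $\delta>0$.

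**Lemma S.1.** *Let $W\in C^2(\mathbb R)$ satisfy $W''\le K_1$.*

*(i) If $e^{-W}$ is a probability density, then $\int e^{tW'}e^{-W}\le e^{K_1t^2/2}$ for all $t$, and $e^{-W}\le(K_1/2\pi)^{1/2}e^{-W'^2/(2K_1)}$.*

*(ii) If $S$ has density proportional to $s^2e^{-W(s)}$, then $E|S|^{-5/2}$ is bounded in terms of $K_1$.*

*Proof.* We have $e^{-W(s-t)}\ge e^{-W(s)}e^{tW'(s)-K_1t^2/2}$. Integrating in $s$ gives the first claim of (i), and integrating in $t$ gives the second.

For (ii), normalize $e^{-W}$ and let $m$ be its supremum, so that $m\le\sqrt{K_1}$. A density bounded by $m$ has second moment at least $1/(12m^2)$. Hence $P(|S|\le t)\le8m^3t^3$, which suffices. ∎

It follows that $f$ is bounded and Lipschitz, that $V'(\varepsilon_1)$ is centered and sub-Gaussian, and that $\Gamma=E(\psi_0V')(\varepsilon_1)>0$. Applying (i) along lines shows that $\nabla U(x_1)$ is centered and sub-Gaussian too. Centering and (C1)(c) then give
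$$\|\nabla U(x)\|\le K(\|x\|+\sqrt p).\tag{S.1}$$

### S.2 Proofs of Lemmas 1 and 2

*Proof of Lemma 1.* (i) For convex $\rho$, the function $\sum_i\rho(r_i-\alpha)$ is jointly convex and submodular in $(r,\alpha)$. Both properties survive minimization over $\alpha$; for submodularity, use $\alpha\vee\alpha'$ and $\alpha\wedge\alpha'$. This handles (M).

In case (R), $L$ is a linear function plus a nonnegative combination of sums of the $k$ largest coordinates. Such a sum equals $\min_\alpha\{k\alpha+\sum_i(r_i-\alpha)_+\}$, so the same argument applies. The invariances are immediate, and boundedness follows from the description of the subgradients below.

(ii) If $\|r-\varepsilon\|\le t\sqrt n$, then $|r_i-\varepsilon_i|\le\sqrt t$ for all but $tn$ indices. Call these indices regular.

In case (R), a subgradient is a convex combination of vectors with coordinates $J\{R_i/(n+1)\}-\bar J_n$, where $(R_i)$ is a ranking of $r$. By the Dvoretzky–Kiefer–Wolfowitz inequality, outside a negligible event, $|R_i/(n+1)-F(\varepsilon_i)|\le C\sqrt t$ for all regular $i$.

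In case (M), $\psi_i\in\partial\rho(r_i-\alpha)$ for some $\alpha$, and $\sum_i\psi_i=0$. The map $\alpha\mapsto E\rho'(\varepsilon_1-\alpha)$ is strictly decreasing. Fix $\eta'>0$. For small $t$, monotonicity of $\partial\rho$ and Hoeffding's inequality at $\alpha_0\pm\eta'/2$ force $|\alpha-\alpha_0|\le\eta'$ outside a negligible event.

In both cases, for regular $i$, the difference $|\psi_i-\psi_0(\varepsilon_i)|$ is at most $o(1)$ plus the oscillation of $J$ near $F(\varepsilon_i)$, or of $\psi_0$ near $\varepsilon_i$, over an arbitrarily short interval. These oscillations are i.i.d. and bounded. Their second moment tends to zero with the length of the interval, because monotone functions are continuous almost everywhere. Hoeffding's inequality finishes the proof. ∎

*Proof of Lemma 2.* Almost surely, $X$ together with the column of ones has full column rank. The objective in (3) is then smooth and strongly convex. So $(X,\varepsilon,v)\mapsto(X,r,b)$ is a bijection with inverse
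$$(X,r,b)\mapsto(X,\ r+Xb,\ X^\top\nabla L_\varsigma(r)).$$
The absolute Jacobian of the inverse is (2). If $\varrho$ is the density of $v$, then $(X,r,b,Q)$ has density
$$\varrho\{X^\top\nabla L_\varsigma(r)\}\,\det(X_Q)^2\prod_{(i,j)\in Q}d_{ij}(r)\prod_ie^{-U(x_i)-V(r_i+x_i^\top b)}.$$
Conditioning on $(r,b,Q)$ and on the linear statistic $X^\top\psi$ gives (i). Only the factors $e^{-V}$ depend on $b$, so integration by parts in $b$ gives (ii). ∎

### S.3 Consistency and Reduction to the Smooth Problem

**Lemma S.2.** *With probability tending to one, $L(\varepsilon-Xb)+v^\top b$ attains its minimum in $b$ for every $\|v\|\le1$. Uniformly in $v$, all minimizers have norm $O_P\{(p/n)^{1/4}\}$.*

*Proof.* Let $0<t\le t_0\le1$, $\|u\|=1$, $r=\varepsilon-tXu$ and $\psi\in\partial L(r)$. All bounds below are uniform in $(t,u,\psi)$.

Shift invariance gives $\sum_i\psi_i=0$. Symmetry and convexity give $\psi_i\le\psi_j$ whenever $r_i<r_j$. Hence $I_s=\{i:\psi_i>s\}$ lies between $\{i:r_i>z_s\}$ and $\{i:r_i\ge z_s\}$ for some $z_s$. With $q_s=|I_s|/n$,
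$$\psi_i=\int_{-K}^K\{1(i\in I_s)-q_s\}\,ds .$$
Truncate $u^\top x_i$ at $\pm(n/p)^{1/4}$ and write the truncated variable as an integral of indicators. By (F1) and (F2), with $\xi=u^\top x_1$,
$$\frac1n u^\top X^\top\psi=-\int_{-K}^KE[\xi\{F(z+t\xi)-F(z)\}]\big|_{z=z_s}\,ds+O_P\{(p/n)^{1/4}\}.$$
The integrand is nonnegative. It is at least $ct$ when $z_s$ lies in a fixed compact set, because $f>0$, $E\xi^2=1$ and $E\xi^4\le C$.

For small $t_0$, Lemma 1(ii) gives, with probability tending to one,
$$\tfrac12E|\psi_0(\varepsilon_1)|\le\frac1n\sum_i|\psi_i|\le2\int_{-K}^Kq_s(1-q_s)\,ds .$$
By (F2) and the tightness of $\varepsilon_1-t\xi$, the quantity $q_s(1-q_s)$ is uniformly small when $|z_s|$ is large. So $z_s$ lies in a fixed compact set for a set of $s$ of measure at least $c$.

Thus $n^{-1}u^\top X^\top\psi\le-ct+O_P\{(p/n)^{1/4}\}$. The convex objective therefore increases along every ray beyond a radius of order $(p/n)^{1/4}$. ∎

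Let $a_0$ be the unit vector for which Theorem 1 is to be proved. If $b^\pm$ minimizes $L(\varepsilon-Xb)\pm a_0^\top b$, comparing objective values gives
$$a_0^\top b^+\le a_0^\top\hat\beta\le a_0^\top b^- .$$
In (3), take $v$ uniform on the ball of radius $\varsigma$ about $\pm a_0$. For fixed $n$, the objective converges locally uniformly as $\varsigma\to0$. By convexity and Lemma S.2, we can choose $\varsigma=\varsigma_n\le1/n$ so that, with probability tending to one, $\varsigma\|r\|\le1$ and $b$ is within $1/n$ of some $b^\pm$.

It therefore suffices to prove the expansion in Theorem 1 for the vector $b$ in (3), with either sign. From now on $(b,r,\psi)$ is given by (3), and $\|v\|\le2$.

The vector $\psi$ is an average of subgradients of $L$ at points within $\varsigma$ of $r$, plus a vector of norm at most $\varsigma\|r\|$. Lemma S.2, (F1) and Lemma 1(ii) give
$$\|b\|=o_P(1),\qquad\|r-\varepsilon\|+\|\psi-\psi_0(\varepsilon)\|=o_P(\sqrt n).\tag{S.2}$$

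Fix a sufficiently small $\delta>0$. All statements below are for $n$ large depending on $\delta$. For $t\in(0,\delta]$, define the $\mathcal G$-measurable event
$$\mathcal A=\{\|b\|\le t,\ \varsigma\|r\|\le1,\ \|\psi\|^2\ge An/2\}.$$
By Lemma 1(ii) and (F1), we can fix $t$ so that
$$\|\psi-\psi_0(\varepsilon)\|\le\delta\sqrt n\quad\text{on }\mathcal A,\text{ outside a negligible event.}\tag{S.3}$$
We have $P(\mathcal A)\to1$. On $\mathcal A$, $\max_i|\psi_i|\le K+1$ and $\|\nabla^2W_i\|\le2K$.

For an index set $I$ with $|I|\le2p+1$, define $\omega^I\in\mathbb R^n$ on $\mathcal A$ by
$$\omega^I_j=\psi_j1(j\notin I)\Big/\sum_{k\notin I}\psi_k^2 .$$
Then $\psi^\top\omega^I=1$ and $\max_j|\omega^I_j|\le C/n$.

### S.4 Control of the Determinant

Let $g_i=\nabla_{x_i}\log|\det X_Q|$. This vanishes for $i\notin B$.

**Lemma S.3.** *On $\mathcal A$, for every unit vector $e$, $E[\{\sum_i(e^\top g_i)^2\}^{5/4}\mid\mathcal G]\le C$.*

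*Proof.* Condition on $\mathcal G$ and on $X(I-ee^\top)$. Then $\det X_Q$ is a linear function of the column $Xe$. It is a nonzero multiple of $S=\gamma^\top Xe$, for a unit vector $\gamma$ supported on $B$. Hence $e^\top g_i=\gamma_i/S$ and $\sum_i(e^\top g_i)^2=S^{-2}$.

Put $m=\gamma-(\gamma^\top\psi)\omega^B$. Then $m^\top\psi=0$, $\gamma^\top m=1$ and $\|m\|^2\le1+Cp/n\le2$. Condition further on the line $Xe+\mathbb Rm$, which respects the constraint $X^\top\psi=v$. By Lemma 2(i), $S$ has conditional density proportional to $s^2e^{-W(s)}$ with $W''\le4K$. Apply Lemma S.1(ii). ∎

### S.5 Moving One Row

Work on $\mathcal A$ and fix $i$. Put $m=e_i-\psi_i\omega^{B\cup\{i\}}$, so that $m^\top\psi=0$ and $m_i=1$. Write $X=X^\circ+mx_i^\top$, and let $\mathcal G_i=\sigma(\mathcal G,X^\circ)$.

Given $\mathcal G_i$, we regard every random quantity as a function of $x=x_i\in\mathbb R^p$. For example, $\varepsilon_i=r_i+x^\top b$. Gradients refer to this dependence, and a superscript $\circ$ denotes the value at $x=0$. Define
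$$\Theta=\sum_j\omega^B_j\nabla W_j(x_j),\qquad\Theta_i=\sum_j\omega_j^{B\cup\{i\}}\nabla W_j(x_j),$$
where $\nabla W_j$ is the ordinary gradient of $W_j$. The bounds on $\omega^I$ and $\nabla^2W_j$ show that
$$\Theta\text{ and }\Theta_i\text{ are }(C/n)\text{-Lipschitz functions of }x.\tag{S.4}$$

Changing $x$ is a rank-one update of $X_Q$, so $\det X_Q$ is affine in $x$. Normalize it to $\ell(x)=\alpha+u^\top x$ with $\|\ell\|_2=1$. The rows in $B\setminus\{i\}$ do not move. Hence $g_i=u/\ell(x)$, and $u=0$ if $i\notin B$. By Lemma 2(i), the conditional density of $x_i$ with respect to $\nu$ is proportional to
$$\ell(x)^2\exp\{-V(r_i+x^\top b)-R(x)\},\qquad\text{where }\nabla R=-\psi_i\Theta_i .\tag{S.5}$$

Let $\mathbb B=\{x:\|x\|\le\delta\sqrt n\}$. For constants $C_1$ and $c_0$, put
$$\mathcal E_i=\mathcal A\cap\{\|\Theta_i^\circ\|\le C_1\delta,\ x_i\in\mathbb B\},\qquad w_i=1+|V'(r_i)|,\qquad\lambda_i=e^{c_0w_i^2}.$$
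Let $\pi$ be the $\nu$-density of $x_i$ given $\mathcal G_i$ and $x_i\in\mathbb B$.

**Lemma S.4.** *For suitable $C_1$ and $c_0$, the following hold uniformly in $i$.*

*(i) The event $\mathcal A\setminus\mathcal E_i$ is negligible.*

*(ii) On $\mathcal E_i$, $\|\pi\|_4\le Ce^{C\delta^2w_i^2}$. If also $i\notin B$, then $\|\pi-1\|_2\le C\delta w_ie^{C\delta^2w_i^2}$.*

*(iii) $P(\sum_i\lambda_i^4>n/\delta)\le C\delta+o(1)$.*

*Proof.* (i) Let $\mathsf S$ have rows $\nabla U(x_j)^\top$. Outside a negligible event,
$$\|\mathsf S\|\le C\sqrt n,\qquad\|\mathsf S^\top\psi_0(\varepsilon)\|\le\delta n,\qquad\sum_j|V'(\varepsilon_j)|\le Cn .$$
The middle bound holds because, given $\varepsilon$, the vector is centered and sub-Gaussian with variance proxy $Cn$ in dimension $p=o(n)$.

By (S.3), $\psi$ remains within $2\delta\sqrt n$ of $\psi_0(\varepsilon)$ after its coordinates in $B\cup\{i\}$ are set to zero. Since $\nabla W_j(x_j)=\nabla U(x_j)+V'(\varepsilon_j)b$, we obtain $\|\Theta_i\|\le C\delta$. Now use (F3) and (S.4).

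(ii) On $\mathcal E_i$, the function $R$ is $C\delta$-Lipschitz on $\mathbb B$. Let $\tilde R$ be a $C\delta$-Lipschitz extension to $\mathbb R^p$, shifted to have $\nu$-mean zero. Put $G=V(r_i)-V(r_i+x^\top b)-\tilde R$. Then
$$\pi=\ell^2e^G1_{\mathbb B}/N,\qquad N=\int_{\mathbb B}\ell^2e^Gd\nu,\qquad|G|\le w_i|x^\top b|+K(x^\top b)^2+|\tilde R| .$$
Since $\|b\|\le\delta$, (C1)(a) and (F3) give, for small $\delta$,
$$\|G\|_8\le C\delta w_i,\qquad\|e^{|G|}\|_8\le Ce^{C\delta^2w_i^2}.\tag{S.6}$$
Also $\|\ell\|_{16}\le C$, $\|\ell\|_2=1$ and $\nu(\mathbb B^c)\to0$. So $\int_{\mathbb B}|\ell|^jd\nu\ge c$ for $j=1,2$. Jensen's inequality under the probability measure proportional to $|\ell|^j1_{\mathbb B}\,d\nu$ yields
$$\int_{\mathbb B}|\ell|^je^Gd\nu\ge ce^{-C\delta w_i},\qquad j=1,2.\tag{S.7}$$
The bound on $\|\pi\|_4$ follows from (S.6) and (S.7).

If $i\notin B$, then $\ell^2=1$. Both $\|e^G1_{\mathbb B}-1\|_2$ and $|N-1|$ are at most $\|G\|_4\|e^{|G|}\|_4+\nu(\mathbb B^c)^{1/2}$, which gives the second bound.

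(iii) By (ii), (C1)(a) and the Cauchy–Schwarz inequality, the $\pi$-probability of $\{K|x^\top b|>w_i/2\}$ is at most
$$C\exp(C\delta^2w_i^2-cw_i^2/\delta^2)\le1/2 .$$
On the complement of this set, $w_i\le2\{1+|V'(\varepsilon_i)|\}$. Since $V'(\varepsilon_i)$ is sub-Gaussian, a small $c_0$ gives
$$E(\lambda_i^41_{\mathcal E_i})\le2E\exp[16c_0\{1+|V'(\varepsilon_i)|\}^2]\le C .$$
Use Markov's inequality, part (i) and $P(\mathcal A)\to1$. ∎

### S.6 An Approximate Stein Identity

Fix a function $\phi_*\in C_c^2(\mathbb R)$, on which the constants may now depend. For $\phi\in\{1,V',\phi_*\}$, put $k_\phi=\phi'-\phi V'$. By (C2), $\phi$ is Lipschitz, and
$$|\phi|+|k_\phi'|\le C(1+|V'|),\qquad|k_\phi|\le C(1+|V'|)^2 .$$
Moreover $Ek_\phi(\varepsilon_1)=\int(\phi f)'=0$. By (S.2), the following limits hold in probability:
$$A_n=\frac{\|\psi\|^2}n\to A,\qquad\Gamma_n(\phi)=\frac1n\sum_i\psi_i\phi(r_i)\to E(\psi_0\phi)(\varepsilon_1),\qquad\kappa_n(\phi)=\frac1n\sum_ik_\phi(r_i)\to0.\tag{S.8}$$

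Let $\mathcal R$ be the event that $\varsigma\|r\|\le1$, that $\sum_i\lambda_i^4\le n/\delta$, and that all averages in (S.8) are within $\delta$ of their limits. It is determined by $r$. On $\mathcal R$, Hölder's inequality gives
$$\sum_i\lambda_i\le n\delta^{-1/4},\qquad\sum_{i\in B}\lambda_i\le\sum_{i\in B}\lambda_i^2\le(2pn/\delta)^{1/2}=o(n),\tag{S.9}$$
and $\max_iw_i\le C\sqrt{\log n}$.

Let $\zeta:\mathbb R^p\to[0,1]$ be smooth, equal to $1$ for $\|b\|\le t/2$ and to $0$ for $\|b\|\ge t$, with $\|\nabla\zeta\|\le4/t$. Put $\chi=1_{\mathcal R}\zeta(b)$. Then $\chi$ is $\mathcal G$-measurable, vanishes off $\mathcal A$, and satisfies $P(\chi\ne1)\le C\delta+o(1)$. Define the finite quantities
$$M=\sqrt n\sup_{\|e\|=1}E\{\chi(|e^\top b|+|e^\top\Theta|)\},\qquad\eta=\delta^{3/4}(1+M).$$

**Lemma S.5.** *Let $\|a\|=1$, and let $c_i$ be $\mathcal G$-measurable with $|c_i|\le1$. Put*
$$\Delta=n^{-1/2}\sum_ic_i\{\phi(\varepsilon_i)a^\top x_i-k_\phi(r_i)a^\top b-\phi(r_i)\psi_ia^\top\Theta\}.$$
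*Then $|E(\chi\Delta)|\le C\eta$. If $\phi=1$, then also $|E\{\chi\Delta\tanh(\sqrt n\,a^\top\Theta)\}|\le C+C\eta$.*

*Proof.* Let $H$ be $1$ or $\tanh(\sqrt n\,a^\top\Theta)$, according to the case.

**Step 1: a Stein kernel.** By (C1)(b), $|\int a^\top x\,G\,d\nu|\le\sqrt K\,\|\nabla G\|_2$ for Lipschitz $G$. The Riesz representation theorem gives a vector field $T$ such that
$$\int a^\top x\,G\,d\nu=\int T^\top\nabla G\,d\nu,\qquad\int\|T\|^2d\nu\le K,\qquad\int T\,d\nu=a .\tag{S.10}$$
This is the construction of Courtade, Fathi and Pananjady (2019). The last identity comes from linear $G$. By smooth truncation, the first identity extends to every $G\in C^1$ for which $(1+\|x\|+\|T\|)|G|+\|T\|\|\nabla G\|$ is $\nu$-integrable.

Define the seminorm $\|u\|_T=\|T^\top u\|_2$. If $\gamma\sim N(0,\int TT^\top d\nu)$, then $\|u\|_T=\sqrt{\pi/2}\,E|\gamma^\top u|$ and $E\|\gamma\|\le\sqrt K$. With $\Xi=\|b\|_T+\|\Theta\|_T+n^{-1/2}$, it follows that
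$$E(\chi\Xi)\le C(1+M)/\sqrt n .\tag{S.11}$$
Diagonalizing $\int TT^\top d\nu$ and using Lemma S.3 gives
$$E\Big(\chi\sum_i\|g_i\|_T^2\Big)\le C .\tag{S.12}$$

**Step 2: the identity for one row.** Fix $i$ and put
$$D=k_\phi(\varepsilon_i)b+\phi(\varepsilon_i)\psi_i\Theta_i,\qquad D^*=k_\phi(r_i)b+\phi(r_i)\psi_i\Theta .$$
Apply (S.10), conditionally on $\mathcal G_i$, to $H\phi(\varepsilon_i)$ times the density (S.5). This gives
$$E[\chi c_iH\{\phi(\varepsilon_i)a^\top x_i-a^\top D^*\}]=E[\chi c_i\{H(T^\top D-a^\top D^*)+2H\phi(\varepsilon_i)T^\top g_i+\phi(\varepsilon_i)T^\top\nabla H\}],\tag{S.13}$$
where $T=T(x_i)$.

We check integrability on $\{\chi>0\}$. The variable $\|T(x_i)\|$ has bounded $L^2$ norm. By Lemma S.3, $\|g_i\|$ has $L^{5/2}$ norm at most $C\sqrt p$. By (S.1) and sub-Gaussianity, each moment of every other factor is bounded by a power of $n$. Hölder's inequality therefore bounds all the integrands in $L^{21/20}$ by a power of $n$.

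This justifies (S.13). Together with Lemma S.4(i), it also allows us to restrict the right side to $\mathcal E_i$, at a cost of $O(n^{-k})$ for every $k$. On $\mathcal E_i$ we may integrate $x$ against $\pi\,d\nu$. The total contribution of each term below is its sum over $i$ divided by $\sqrt n$.

**Step 3: the last term of (S.13).** It vanishes if $H=1$. Otherwise $\phi=1$, and $\|\nabla H\|\le C/\sqrt n$ by (S.4). Its total contribution is then at most $C$.

**Step 4: the determinant term.** Let $i\in B$, and recall that $g_i=u/\ell$. By (S.6) and the Cauchy–Schwarz inequality,
$$\int|\phi(\varepsilon_i)T^\top g_i|\,\pi\,d\nu=\frac1N\int_{\mathbb B}|\phi(\varepsilon_i)|\,|T^\top u|\,|\ell|\,e^Gd\nu\le\frac CN\|u\|_T\,w_ie^{C\delta^2w_i^2}.$$
By (S.7),
$$\int\|g_i\|_T\,\pi\,d\nu=\frac{\|u\|_T}N\int_{\mathbb B}|\ell|e^Gd\nu\ge\frac cN\|u\|_Te^{-C\delta w_i}.$$
For small $\delta$, the first integral is thus at most $C\lambda_i$ times the second. By (S.9) and (S.12), the total contribution is at most
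$$\frac C{\sqrt n}E\Big(\chi\sum_{i\in B}\lambda_i\|g_i\|_T\Big)\le C\Big(\frac p{n\delta}\Big)^{1/4}=o(1).$$

**Step 5: the main term.** For $i\in B$ we have $\Theta=\Theta_i$. For $i\notin B$,
$$\Theta-\Theta_i=\omega_i^B\{\nabla W_i(x_i)-\psi_i\Theta_i\}.$$
On $\mathcal E_i\cap\mathcal R$, (S.1) and the bound on $w_i$ give $\|\nabla W_i(x)\|\le C\delta\sqrt n$ for $x\in\mathbb B$. Together with (S.4), this shows that throughout $\mathbb B$,
$$\|\Theta_i-\Theta_i^\circ\|+\|\Theta-\Theta_i^\circ\|\le C\delta/\sqrt n,\qquad|H-H^\circ|\le C\delta .\tag{S.14}$$

Put $D^\circ=k_\phi(r_i)b+\phi(r_i)\psi_i\Theta_i^\circ$ and $\Xi_i=\|b\|_T+\|\Theta_i^\circ\|_T+n^{-1/2}$. By (S.14), $\Xi_i\le C\Xi$ on $\mathcal E_i\cap\mathcal R$. Split
$$T^\top D-a^\top D^*=T^\top(D-D^\circ)+(T-a)^\top D^\circ+a^\top(D^\circ-D^*).$$

For the first part, write $s=x^\top b$. On $\mathbb B$,
$$|T^\top(D-D^\circ)|\le C\Big\{|s|(w_i+|s|)\,|T^\top b|+|s|\,|T^\top\Theta_i^\circ|+(w_i+|s|)\,\|T\|\frac\delta{\sqrt n}\Big\}.$$
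Since $\|s\|_8\le C\delta$, Hölder's inequality with exponents $(4,2,4)$ bounds its integral against $\pi\,d\nu$ by $C\delta w_i\|\pi\|_4\Xi_i$.

For the second part, $D^\circ$ and $H^\circ$ do not depend on $x$, and $\int(T-a)\,d\nu=0$. Therefore
$$\Big|\int H(T-a)^\top D^\circ\,\pi\,d\nu\Big|\le\|D^\circ\|_T\|H\pi-H^\circ\|_2\le Cw_i^2\,\Xi_i(\|\pi-1\|_2+\delta\|\pi\|_2).$$

The third part is at most $Cw_i\delta/\sqrt n$, by (S.14).

Lemma S.4(ii) now gives
$$\Big|\int H(T^\top D-a^\top D^*)\,\pi\,d\nu\Big|\le C\lambda_i\{\delta+1(i\in B)\}\,\Xi_i .$$
By (S.9), $\sum_i\lambda_i\{\delta+1(i\in B)\}\le2n\delta^{3/4}$. By (S.11), the total contribution is at most $C\eta$. Adding Steps 3–5 proves the lemma. ∎

### S.7 Proof of Theorem 1

For a unit vector $a$, write
$$Z=\sqrt n\,a^\top b,\qquad\tilde Z=\sqrt n\,a^\top\Theta,\qquad S_\phi=n^{-1/2}\sum_i\phi(\varepsilon_i)a^\top x_i .$$

**Step 1: the conditional mean of $S_\phi$.** Let $\theta$ be $\mathcal G$-measurable with $|\theta|\le1$. Apply Lemma S.5 with $\phi=1$ and $c_i=\theta\psi_i/(K+1)$. Since $k_1=-V'$ and $\sum_i\psi_ia^\top x_i=a^\top v=O(1)$,
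$$|E[\chi\theta\{A_n\tilde Z-\Gamma_n(V')Z\}]|\le C\eta .\tag{S.15}$$
The second bound of that lemma, together with $z\tanh z\ge|z|-1$, similarly gives
$$E(\chi|\tilde Z|)\le C+CE(\chi|Z|)+C\eta .\tag{S.16}$$
Taking instead a general $\phi$ and $c_i=\theta$ gives
$$|E[\chi\theta\{S_\phi-\kappa_n(\phi)Z-\Gamma_n(\phi)\tilde Z\}]|\le C\eta .$$

The ratio $\Gamma_n(\phi)/A_n$ is $\mathcal G$-measurable and bounded on $\mathcal R$, so (S.15) eliminates $\tilde Z$. Replacing the averages in (S.8) by their limits costs at most $C\delta M$. Choosing $\theta$ to be the appropriate sign, we obtain
$$E\{\chi\,|E(S_\phi\mid\mathcal G)-\Lambda(\phi)Z|\}\le C\eta,\qquad\Lambda(\phi)=\frac\Gamma A\,E(\psi_0\phi)(\varepsilon_1).\tag{S.17}$$

**Step 2: Stein's equation.** Let $q\in C^1(\mathbb R)$ satisfy $|q|\le1$ and $|q'|\le1$. Lemma 2(ii), applied to $\zeta(b)q(\sqrt n\,a^\top b)$, gives
$$E\{\chi q'(Z)\}=E\{\chi q(Z)S_{V'}\}+O\{1/(t\sqrt n)\}.$$
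Since $\Lambda(V')=\sigma^{-2}$, (S.17) yields
$$|E[\chi\{q'(Z)-\sigma^{-2}Zq(Z)\}]|\le C\eta .\tag{S.18}$$

**Step 3: bounding $M$.** Taking $q=\tanh$ in (S.18) gives $E(\chi|Z|)\le C+C\eta$. By (S.16), the same bound holds for $E(\chi|\tilde Z|)$. Both bounds are uniform in $a$, so
$$M\le C+C\delta^{3/4}(1+M).$$
Since $M$ is finite, $M\le C$ for small $\delta$. Hence $\eta\le C\delta^{3/4}$.

**Step 4: normality.** Let $g$ be bounded and continuous, and let $\bar g$ be its mean under $N(0,\sigma^2)$. The equation $q'(z)-\sigma^{-2}zq(z)=g(z)-\bar g$ has a bounded $C^1$ solution with bounded derivative (Chen, Goldstein and Shao, 2011, Lemma 2.4). By (S.18) and $P(\chi\ne1)\le C\delta+o(1)$,
$$\limsup_n|Eg(Z)-\bar g|\le C\delta^{3/4}\sup|g| .$$
Neither $Z$ nor $\mathcal G$ depends on $\delta$. Letting $\delta\to0$ gives $Z\xrightarrow{d}N(0,\sigma^2)$.

**Step 5: linearity.** In the same way, (S.17) gives $E(S_\phi\mid\mathcal G)-\Lambda(\phi)Z\to0$ in probability for every $\phi\in C_c^2$. We have $E(S_\phi-S_{\psi_0})^2=E(\phi-\psi_0)^2(\varepsilon_1)$ and $\Lambda(\psi_0)=\Gamma$. Approximating $\psi_0$ in $L^2(f)$ therefore gives
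$$E(S_{\psi_0}\mid\mathcal G)=\Gamma Z+o_P(1)\xrightarrow{d}N(0,A).$$
By Fatou's lemma, $\liminf_nE\{E(S_{\psi_0}\mid\mathcal G)^2\}\ge A$. But $ES_{\psi_0}^2=A$. Consequently $S_{\psi_0}-E(S_{\psi_0}\mid\mathcal G)\to0$ in $L^2$, and
$$Z=S_{\psi_0}/\Gamma+o_P(1).$$
Take $a=a_0$. The expansion holds for both signs of the tilt, so the reduction in Section S.3 completes the proof. ∎

### S.8 Proofs of Corollary 1 and Proposition 1

*Proof of Corollary 1.* The estimate $\hat\sigma$ is unchanged by a common shift of the residuals, so the normalization of Section S.1 applies. By (F2), Lemma S.2 and the boundedness of $f$,
$$\sup|\hat F-F|=O_P\{(p/n)^{1/4}\}=o_P(h_n).$$
Since $f$ is Lipschitz, $\hat f$ is uniformly consistent, and $\hat\sigma\to\sigma$ in probability. By (F1), $\|\hat\Sigma-I\|\to0$ in probability. Theorem 1 and the Cramér–Wold device give
$$\sqrt n\,(R_nR_n^\top)^{-1/2}R_n\hat\beta\xrightarrow{d}N(0,\sigma^2I_d).$$
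Slutsky's lemma finishes the proof. ∎

*Proof of Proposition 1.* Put $w=X(X^\top X)^{-1}a/\{a^\top(X^\top X)^{-1}a\}$. Then $\|w\|^2$ has the $\chi^2_{n-p+1}$ law. By equivariance, replacing $\varepsilon$ with $\varepsilon+sw/\sqrt n$ adds $s$ to $\sqrt n\,a^\top\hat\beta$.

We have $EV'(\varepsilon_1)=0$ and $EV''(\varepsilon_1)=I_f$. The Kullback–Leibler divergence between the two laws of the data is therefore
$$E\sum_i\{V(\varepsilon_i-sw_i/\sqrt n)-V(\varepsilon_i)\}\le\frac{s^2I_f(n-p+1)}{2n}+C|s|^3 .$$
The divergence does not increase under measurable maps and is lower semicontinuous under weak convergence. Hence
$$\frac{s^2}{2\sigma_*^2}\le\frac{s^2I_f(1-\kappa)}2+C|s|^3 .$$
Divide by $s^2$ and let $s\to0$. ∎
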